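\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calJ}{{\mathcal J}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\op}{\operatorname}
\newcommand{\Perf}{{\calA_g^{\op{Perf}}}}
\newcommand{\Perfh}{{\calA_h^{\op{Perf}}}}
\newcommand{\Perfl}{{\calA_g^{\op{Perf}}(\ell)}}
\newcommand{\Sp}{\op{Sp}}
\newcommand{\GL}{\op{GL}}
\newcommand{\Sym}{\op{Sym}}
\newcommand{\ch}{\op{ch}}
\newcommand{\Td}{\op{Td}}
\newcommand{\tr}{\op{tr}}
\newcommand{\rk}{\op{rk}}
\newcommand{\Prob}{\op{Prob}}
\newcommand{\bas}{\op{bas}}

\theoremstyle{plain}
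\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Hilbert functions and intersection numbers of divisors on the
perfect cone compactification of $\calA_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the Euler characteristic of every automorphic vector bundle,
twisted by any negative multiple of the boundary, on the perfect cone
compactification of $\calA_g$ with level $\ell\ge3$. The answer is given
by special values of zeta functions of lattices without short vectors.
From the leading terms we determine which top intersection numbers of
the Hodge and boundary divisors are non-zero. We find their signs, and
a product formula for them whose relative error is exponentially small
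in $g$, uniformly in the exponents.
\end{abstract}

\section{Introduction}
\label{sec:intro}
The moduli space $\calA_g$ of principally polarized abelian varieties
has many toroidal compactifications. The perfect cone compactification
$\Perf$ has the advantage that its boundary $D$ is irreducible. If $L$
is the determinant of the Hodge bundle $\EE$, then the sections of
$kL-mD$ are the Siegel modular forms of weight $k$ which vanish to order
at least $m$ at the boundary. Shepherd-Barron \cite{sb} proved that
$12L-D$ is nef, and asked for the numbers
$$
  a_N^{(g)}:=\langle L^{G-N}D^N\rangle_\Perf,\qquad G:=g(g+1)/2. \eqno(*)
$$
For $0\le r\le g$ we write
$$
  h:=g-r,\qquad G_h:=h(h+1)/2,\qquad N_r:=G-G_h=rh+G_r .
$$
Erdenberger, Grushevsky and Hulek \cite{egh} computed $(*)$ for
$N<N_3=3g-3$. They found that only $N_0,N_1,N_2$ contribute in this
range, and conjectured that $a_N^{(g)}$ always vanishes unless $N$ is
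one of the $N_r$.

The numbers $(*)$ give only the leading coefficients of the Hilbert
function $\chi(kL-mD)$. In this paper we determine the whole function on
the level covers, with coefficients in any automorphic bundle.

By a lattice we mean a Euclidean lattice. The norm of a vector is its
squared length, and $\det$ is the Gram determinant. For $m\ge1$ put
$$
  \zeta_r(m,s):=\sum_{\Lambda}\frac{1}{|\op{Aut}\Lambda|\,(\det\Lambda)^{s}},
$$
summed over the classes of even lattices of rank $r$ in which all
non-zero vectors have norm at least $2m$. Thus $\zeta_0=1$. For a
rational representation $\sigma$ of $\GL(g,\CC)$ put
$$
  P_r(\sigma):=\left\langle \ch\sigma(\EE\oplus\calO^r)\,e^{-rL/2}\,
  \Td(\Sym^2\EE^\vee)\right\rangle_\Perfh .
$$
These numbers are known from Hirzebruch--Mumford proportionality
\cite{mu}, \cite{vdg2}. For instance
$$
  P_r({\det}^k)=\frac{a_0^{(h)}}{G_h!}\prod_{1\le i\le j\le h}
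  \Bigl(k-\frac{r+i+j}{2}\Bigr),\qquad
  a_0^{(h)}=\frac{G_h!}{2^h}\prod_{j=1}^h\frac{|\zeta(1-2j)|}{(2j-1)!!}.
$$
Let $D_\ell$ be the reduced boundary of the cover $\Perfl$ of full level
$\ell$, and let $\nu_g:=|\Sp(2g,\ZZ/\ell\ZZ)|$.

\begin{thm}\label{thm:hilbert}
The function $\zeta_r(m,s)$ extends meromorphically to $\CC$ and is
holomorphic for $\op{Re}s<1$. For all $g\ge1$, $\ell\ge3$, $m\ge1$ and
all $\sigma$,
\begin{equation}\label{eq:main}
  \chi\bigl(\Perfl,\sigma(\EE)(-mD_\ell)\bigr)
  =\nu_g\sum_{r=0}^g\ell^{-N_r}P_r(\sigma)\,\zeta_r(m,r-g).
\end{equation}
The higher cohomology vanishes if $\sigma=\det^k$ with
$k>g+1+12(m-1)/\ell$, or if $\sigma$ is irreducible of highest weight
$k_1\ge\dots\ge k_g>2g+12(m-1)/\ell$. In these cases (\ref{eq:main}) is
the dimension of the space of modular forms of weight $\sigma$ and level
$\ell$ vanishing to order at least $m$.
\end{thm}

To describe the leading terms, let $\calL_r$ be the space of isometry
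classes of lattices of rank $r$, with the measure fixed in Section
\ref{sec:zeta}. Let $M(\Lambda)$ be the set of pairs $\pm v$ of
primitive vectors of norm less than $2$. Put
$\mu(\Lambda):=\sum(-1)^{|I|}$, summed over the subsets
$I\subset M(\Lambda)$ which span $\Lambda\otimes\QQ$.

\begin{thm}\label{thm:numbers}
Let $Q$ be a polynomial of weighted degree $G-N$ in the classes
$\lambda_i=c_i(\EE)$. Then $\langle Q\,D^N\rangle_\Perf=0$ unless
$N=N_r$ for some $r$, in which case
$$
  \langle Q\,D^{N}\rangle_\Perf=(-1)^{N-r}N!\;\theta_{g,r}\;
  \langle Q(\lambda_1,\dots,\lambda_h,0,\dots,0)\rangle_\Perfh,
$$
where $\theta_{g,r}:=\int_{\calL_r}|\mu|\det^h>0$. In particular
$a_N^{(g)}\ne0$ if and only if $N$ is one of the $N_r$.
\end{thm}

This gives both the vanishing conjectured in \cite{egh} and its
converse. Although the perfect cones have been classified only in small
rank, the size of all the non-zero numbers can be determined.

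\begin{thm}\label{thm:product}
Let $1\le r\le g$, $N=N_r$ and $d:=2g-r+1$. Then
$$
  a_N^{(g)}=(1-\varepsilon_{g,r})\,(-1)^{N-r}\,\frac{2^{N-2r}N!}{r!}\,a_0^{(g-r)}
  \prod_{j=0}^{r-1}
  \frac{\pi^{j/2}\,\Gamma(\frac{d-j}{2})\,\zeta(d-j)}{\Gamma(\frac d2+1)\,\zeta(d)},
$$
where $0\le\varepsilon_{g,r}<1$ and $\varepsilon_{g,r}\le Cr^2(3/4)^{d/2}$
with an absolute constant $C$. For $r=1$ the error is zero, and for
$r\ge2$ the base $3/4$ is optimal.
\end{thm}

Since $d>g$, the error tends to zero uniformly in $r$. The case $r=g$
gives the asymptotics of the top self-intersection number $D^G$.

The numbers $(*)$ were found by van der Geer \cite{vdg1} for $g\le3$,
and in \cite{egh4} for $g=4$. Recent work on boundary classes includes
\cite{cmop} and the study of torus rank one in \cite{bfim}. For $m=1$
the function $\zeta_r$ is Shintani's zeta function \cite{sh}, whose
special values were computed by Ibukiyama and Saito \cite{is}. The
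dimension formula for $m=1$ is due to Wakatsuki \cite{wa}, who used
Arthur's trace formula; Tsushima \cite{ts} had treated $g=3$ by
Riemann--Roch. Our proof does not use these results. A relation between
boundary intersection numbers and zeta values was first found by
Hirzebruch for Hilbert modular cusps, and is the subject of a conjecture
of Satake, see \cite{gs}. Estimating the number of forms with a given
vanishing order by means of Jacobi forms goes back to Tai \cite{tai},
see also \cite{br}, \cite{bbhj}.

We do not analyze the boundary strata. Instead we replace Tai's
estimate by an exact resolution on the Satake compactification. By
induction, it shows that the difference of the two sides of
(\ref{eq:main}) does not depend on the vanishing conditions imposed. We
then impose very high orders of vanishing and average over them. Both
sides become polynomials up to a negligible error, and their constant
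terms agree.

We work over $\CC$. Intersection numbers without level are taken on the
stack, so that $D$ pulls back to $\ell D_\ell$ under a cover of degree
$\nu_g$.

\section{Fourier--Jacobi expansions on the level cover}
\label{sec:fj}
We fix $\ell\ge3$ and $\sigma$, and let $\Gamma\subset\Sp(2g,\ZZ)$ be the
principal congruence subgroup of level $\ell$. A {\it form} is a
holomorphic section of the homogeneous bundle $\sigma(\EE)$ on an open
subset of the Siegel space $\HH_g$. We denote by $|\cdot|$ an invariant
hermitian norm on this bundle. Sheaves are taken in the analytic
topology. For the standard facts on compactifications see \cite{amrt},
\cite{fc}, \cite{fr}.

The rational boundary components $\HH_W$ correspond to the primitive
isotropic subgroups $W\subset\ZZ^{2g}$. In a symplectic basis adapted to
$W$ we write
$$
  \tau=\begin{pmatrix}\tau_1&z\\ {}^tz&\tau_2\end{pmatrix},\qquad
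  Y(\tau):=\op{Im}\tau_2-{}^t(\op{Im}z)(\op{Im}\tau_1)^{-1}\op{Im}z .
$$
Here $\tau_1\in\HH_W$, and $Y(\tau)$ is a positive definite quadratic
form on $W^\vee$. Put ${\bf e}(A):=\exp(\pi i\tr(A)/\ell)$. If $T$ is an
even symmetric bilinear form on $W$, we say that a form has {\it type}
$(W,T)$ if it equals $\phi(\tau_1,z){\bf e}(T\tau_2)$. This does not
depend on the adapted basis.

An {\it index} is a pair $y=(W_y,T_y)$ of this kind with $T_y$ positive
definite. We regard it as an even lattice, and we allow $y=0$. We write
$y\le x$ if $W_y\subset W_x$ and $T_x$ restricts to $T_y$. The quotient
of a lattice by a primitive sublattice is always given the metric
obtained by orthogonal projection, so $\det x=\det y\cdot\det(x/y)$.

The stabilizer $\Gamma_y$ acts on $W_y$ through a finite group. Since
$\ell\ge3$, it therefore fixes $W_y$ pointwise. By reduction theory
there are only finitely many $\Gamma_y$-orbits of indices $x\ge y$ of
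bounded determinant.

Let $S_y$ be the quotient of $\bigcup_{W\supset W_y}\HH_W$ by
$\Gamma_y$. It is the Satake compactification of $\calA_{g-\rk y}(\ell)$,
and for $y\le x$ there is a finite map $S_x\to S_y$. For $p\in\HH_W$
with $W\supset W_y$, the stabilizer $\Gamma_{y,p}$ acts trivially on
$\HH_W$. By the definition of the Satake topology, a germ at $p$ of a
$\Gamma_y$-invariant form is a $\Gamma_{y,p}$-invariant form on one of
the sets
$$
  \Omega_y(U,c):=\{\tau\in\HH_g:\ \tau_1\in U,\
  Y(\tau)\text{ has minimum}>c\text{ on }(W/W_y)^\vee\},
$$
where $U$ is a small neighborhood of $p$ and $c$ is large. Such a germ
has a Fourier--Jacobi expansion $\sum f_T$ with $f_T$ of type $(W,T)$.

We let $\calJ_y$ be the sheaf on $S_y$ of $\Gamma_y$-invariant forms of
type $y$ in whose expansions only positive definite $T$ occur. Its
global sections are the Jacobi cusp forms of index $y$. We shall see in
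Lemma \ref{lm:parabolic} that it is coherent.

Let $w(T)$ be the smallest trace of $T$ in a basis of $W$, and put
$$
  \|f_T\|_U:=\sup\{|f_T(\tau)|:\ \tau_1\in U,\ Y(\tau)=T^{-1}\}.
$$
Both quantities are compatible with the action of the stabilizer of $p$.

\begin{lm}\label{lm:stalk}
The stalk of $\calJ_y$ at $p\in\HH_W$ consists of the germs of
$\Gamma_{y,p}$-invariant families $(f_T)$, with $f_T$ of type
$(W,T)\ge y$, such that
\begin{equation}\label{eq:growth}
  \|f_T\|_U\le Ce^{Cw(T)}\quad\text{for all }T,\text{ for some }U\text{ and }C.
\end{equation}
\end{lm}
\begin{proof}
We may assume $W\neq0$. Let $\det Y\ge1$ and $t=\tr(TY)$. The
eigenvalues of $TY$ lie between $t^{1-\rk W}$ and $t$. Changing only
$\tau_2$, we see that the two quantities
\begin{equation}\label{eq:compare}
  \sup\{|f_T(\tau)|:\tau_1\in U,\ Y(\tau)=Y\}\qquad\text{and}\qquad
  e^{-\pi t/\ell}\|f_T\|_U
\end{equation}
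differ by a factor bounded by a fixed polynomial in $t$.

Let $f$ be a germ, and fix a basis of $W_y$. For every $T$ we can extend
it to a basis $(v_i)$ of $W$ with $\sum T[v_i]\le Cw(T)$: take a reduced
basis of $W/W_y$ and lift it with an error at most the covering radius
of $y$. The bases extending the given one form finitely many orbits
under $\Gamma_{y,p}$. Fix a large $c'$ and shrink $U$. The points with
$\tau_1\in\overline U$ and $Y(\tau)=c'\sum v_i\otimes v_i$ for such a
basis then form a compact set modulo $\Gamma_{y,p}$. So $|f|$ is bounded
on this set. Averaging over $\op{Re}\tau_2$ gives the same bound for all
$|f_T|$, and (\ref{eq:compare}) gives (\ref{eq:growth}).

Conversely, assume (\ref{eq:growth}). If $Y$ has minimum $>c$ on
$W^\vee$, then in a Minkowski reduced basis $Y\ge c_0c\cdot{\bf 1}$,
with $c_0>0$ depending only on the rank. Hence $t\ge c_0c\,w(T)$, and by
(\ref{eq:compare}) the series $\sum f_T$ converges locally uniformly on
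$\Omega_0(U,c)$ for large $c$. Any point of $\Omega_y(U,c)$ can be moved
into $\Omega_0(U,c)$ by adding to $\tau_2$ an element of
$i\Sym^2(W_y\otimes\RR)$. This multiplies all terms by the same
constant, so the series converges on $\Omega_y(U,c)$. Its expansions at
nearby boundary points involve only restrictions of the forms $T$, and
these are positive definite.
\end{proof}

A {\it vanishing condition} for $y$ is a set $\calB$ of indices $b>y$
which consists of finitely many $\Gamma_y$-orbits. For $x\ge y$ the set
$\calB(x):=\{b\in\calB:b\le x\}$ is finite, because its members are
generated by vectors of bounded norm. Let
$\calJ_y^\calB\subset\calJ_y$ be the subsheaf of forms in whose
expansions only indices $x$ with $\calB(x)=\emptyset$ occur. In general
it is only a sheaf of vector spaces.

Call $I\subset\calB(x)$ {\it spanning} if $W_y$ and the $W_b$, $b\in I$,
span $W_x\otimes\QQ$. Put $\mu_\calB(x):=\sum(-1)^{|I|}$, summed over
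the spanning subsets. If there is a spanning subset, then $\det x$ is
bounded, so only finitely many orbits of $x$ are involved. Since every
subset of $\calB(x')$ is spanning for exactly one $x\le x'$, we have
\begin{equation}\label{eq:moebius}
  \sum_{y\le x\le x'}\mu_\calB(x)=
  \begin{cases}1&\text{if }\calB(x')=\emptyset,\\0&\text{otherwise.}\end{cases}
\end{equation}

\begin{prop}\label{prop:resolution}
The total cohomology of $\calJ_y^\calB$ is finite-dimensional, and
$$
  \chi(\calJ_y^\calB)=\sum_{x\ge y\bmod\Gamma_y}\mu_\calB(x)\,\chi(\calJ_x).
$$
\end{prop}
\begin{proof}
Consider the pairs $(x,I)$ with $I\subset\calB(x)$ spanning and $|I|=j$.
Let $\calC^j$ be the sheaf on $S_y$ of $\Gamma_y$-invariant families
$(f_{x,I})$, alternating in the elements of $I$, where $f_{x,I}$ is a
section of $\calJ_x$. The group $\Gamma_x$ fixes each element of $I$.
Hence $\calC^j$ is the direct sum, over the finitely many orbits of
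pairs, of the pushforwards of the $\calJ_x$ under the finite maps
$S_x\to S_y$. In particular $\calC^0=\calJ_y$, and $\calC^j=0$ for large
$j$.

Define a $\CC$-linear map $\partial:\calC^j\to\calC^{j+1}$ as follows.
For $b\in I'$ let $x_b\le x'$ be the index spanned by $I'\setminus b$.
Then $(\partial f)_{x',I'}$ is the alternating sum of the
Fourier--Jacobi components of type $x'$ of the forms
$f_{x_b,I'\setminus b}$.

The stalk of $\calC^j$ at $p\in\HH_W$ is the sum of the stalks of the
$\calJ_x$ at $p$, over the finitely many $\Gamma_{y,p}$-orbits of pairs
with $W_x\subset W$. Condition (\ref{eq:growth}) is the same for all of
them. So by Lemma \ref{lm:stalk} this stalk consists of the
$\Gamma_{y,p}$-invariant alternating families $(f_{T,I})$ which satisfy
(\ref{eq:growth}), where $(W,T)\ge y$ and $I$ is now an {\it arbitrary}
$j$-element subset of $\calB(W,T)$.

For each $T$ the map $\partial$ is the augmented coboundary of the
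simplex with vertex set $\calB(W,T)$. If this set is non-empty, then
$$
  (Hf)_{T,I}:=\frac1{|\calB(W,T)|}\sum_{b\in\calB(W,T)}f_{T,(b,I)}
$$
is a contracting homotopy. It preserves both invariance and
(\ref{eq:growth}). Thus $\calC^\bullet$ is a resolution of
$\calJ_y^\calB$, and the claim follows.
\end{proof}

\section{Riemann--Roch on average}
\label{sec:rr}
In this section $y$ is an index of rank $r<g$, and $h=g-r$. We choose a
$\GL(h,\ZZ)$-admissible fan such that the toroidal compactification
$\pi:X\to S_y$ of $\calA_h(\ell)$ is smooth and projective, with smooth
boundary components $D_i$. We can assume that the fan refines the
perfect cone decomposition and has a {\it polarization function}
$\varphi$, see \cite{amrt}, \cite{fc}. This is an invariant function
which is positive away from $0$, is linear on each cone, has values of
bounded denominator at the integral points, and satisfies
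$\varphi(u+u')\ge\varphi(u)+\varphi(u')$, with equality only if $u$ and
$u'$ lie in a common cone.

We identify a ray $\rho$ with its primitive integral generator. If
$\varphi_i$ is the value of $\varphi$ on the rays belonging to $D_i$,
then $-\sum\varphi_iD_i$ is $\pi$-ample.

For any lattice $\Lambda$ of rank at most $h$ the fan induces a set of
rays in $\Sym^2(\Lambda\otimes\QQ)$. If $T$ is the Gram matrix, we put
$\langle\Lambda,\rho\rangle:=\frac12\tr(T\rho)$. The {\it support} of
$\rho$ is the smallest primitive sublattice from which it comes. Call a
lattice {\it $c$-small} if it is spanned over $\QQ$ by its vectors of
norm at most $c$. We shall use two facts:
\begin{itemize}
\item[(a)] $v\otimes v$ is a ray for every primitive vector $v$;
\item[(b)] the support of $\rho$ is $C\langle\Lambda,\rho\rangle$-small,
with $C$ depending only on the fan.
\end{itemize}
The first holds because forms of rank one are extremal. The second holds
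because there are finitely many orbits of rays.

For positive real numbers $a=(a_i)$ let $\calB_a$ be the set of indices
$b>y$ such that $b/y$ is the support of a ray $\rho$, belonging to some
$D_i$, with $\langle b/y,\rho\rangle<a_i$. By (b) this is a vanishing
condition, and it is empty for small $a$. We write $aD:=\sum a_iD_i$ and
$$
  \ch_y:=\det(\ell T_y)^h\,e^{-rL/2}\ch\sigma(\EE\oplus\calO^r)\in H^*(X,\QQ).
$$

\begin{lm}\label{lm:parabolic}
There are vector bundles $\calV_a$ on $X$, defined for all real $a$,
with $\calV_{a+a'}=\calV_a(-a'D)$ for integral $a'$ and with only
finitely many distinct members for bounded $a$, such that
\begin{itemize}
\item[{\rm(i)}] $\pi_*\calV_a=\calJ_y^{\calB_a}$ if all $a_i>0$; in
particular $\calJ_y$ is coherent;
\item[{\rm(ii)}] the periodic function $a\mapsto e^{aD}\ch\calV_a$ has
mean value $\ch_y\prod_i\frac{1-e^{-D_i}}{D_i}$.
\end{itemize}
\end{lm}
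\begin{proof}
Write $T=T_y$. The automorphy factors of the pointwise stabilizer of
$W_y$ lie in the group $K$ of matrices
$\left(\begin{smallmatrix}*&*\\0&{\bf 1}_r\end{smallmatrix}\right)$. So
we may allow $\sigma$ to be any rational representation of $K$. Put
$u_\xi=\left(\begin{smallmatrix}{\bf 1}&\xi\\0&{\bf 1}\end{smallmatrix}\right)$.
Fourier expansion in $z$ shows that the forms of type $y$ which are
invariant under the Heisenberg subgroup of $\Gamma_y$ are the series
\begin{equation}\label{eq:theta}
  f=\sum_{\xi\in\ZZ^{h\times r}T^{-1}}\sigma(u_\xi)F_\xi(\tau_1)\,
  {\bf e}\bigl(T(\tau_2+2\,{}^t\xi z+{}^t\xi\tau_1\xi)\bigr),
\end{equation}
where the $F_\xi$ are arbitrary holomorphic functions depending only on
$\xi$ modulo $\ell\ZZ^{h\times r}$. Hence on $\calA_h(\ell)$ the sheaf
$\calJ_y$ is a vector bundle of rank $\det(\ell T)^h\dim\sigma$.

Consider a boundary point of $X$ lying over $\HH_W$, and use coordinates
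adapted to $W_y\subset W$. The translations of $\tau_1$ in $\Gamma_y$
multiply each $F_\xi$ by a root of unity. Thus $F_\xi$ is a
single-valued function times a monomial, with rational exponents, in the
local equations of the $D_i$. We define $\calV_a$ by requiring all
$F_\xi$ to have order at least $a_i$ along $D_i$.

A term of $F_\xi$ of type $(W/W_y,\overline T)$ has order
$\frac12\tr(\overline T\rho)$ along the divisor of $\rho$. By
(\ref{eq:theta}) it contributes to $f$ only terms whose type has
quotient form $\overline T$ on $W/W_y$. As $\calV_a$ is locally
generated by such terms, it does not depend on the coordinates, and (i)
follows.

By construction the $\calV_a$ form a locally abelian parabolic bundle,
that is, locally a sum of parabolic line bundles. Let $q$ be a common
denominator of its weights. It corresponds to a vector bundle
$\widetilde\calV(\sigma)$ on the stack of $q$-th roots of the $D_i$,
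with local frames given by the constant $F_\xi$. The theorem of Iyer and
Simpson \cite[Theorem 1.1]{iysi} states that for any such parabolic
bundle
$$
  \sum_a e^{aD}\ch\calV_a=\ch\widetilde\calV\cdot\sum_a e^{aD},
$$
where each $-a_i$ runs through $0,\frac1q,\dots,\frac{q-1}q$. Since
$\calV_a$ is constant on the cubes $a-[0,1/q)^{\#\{i\}}$, the sums can
be replaced by integrals over $-1<a_i\le0$. So for (ii) it remains to
show that $\ch\widetilde\calV(\sigma)=\ch_y$.

The local frames show that $\widetilde\calV(\sigma)$ is exact in
$\sigma$. They also show that
$\widetilde\calV(\sigma)=\widetilde\calV({\bf 1})\otimes\sigma(\EE)$ if
$\sigma$ factors through $\GL(h,\CC)$, as every irreducible
representation of $K$ does. Hence we may assume $\sigma$ trivial. Then
(\ref{eq:theta}) is the usual theta decomposition for the even form
$\ell T$. By the theta transformation formula \cite[\S3]{zi}, the vector
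$(F_\xi)$ transforms with weight $-r/2$ under a representation of the
integral metaplectic group with finite image. Thus
$\widetilde\calV({\bf 1})^{\otimes2}\otimes L^r$ is flat, and
$\ch\widetilde\calV({\bf 1})=\det(\ell T)^he^{-rL/2}$.
\end{proof}

We now average over $a$. Choose a small $\delta>0$ and a smooth
non-decreasing function $\eta$ which is $0$ on $(-\infty,1-\delta]$ and
$1$ on $[1+\delta,\infty)$. Let $\omega$ be the probability measure for
which the $a_i$ are independent and $\omega(a_i\le u)=\eta(u/\varphi_i)$.
For lattices of rank at most $h$ put
\begin{equation}\label{eq:Psi}
  \Psi(\Lambda):=\prod_\rho\eta\bigl(\langle\Lambda,\rho\rangle/\varphi(\rho)\bigr).
\end{equation}
By (b) the product is locally finite. For a function $f$ of lattices we
denote by $f_R$ the function obtained by first dividing the Gram matrix
by $R$.

\begin{prop}\label{prop:average}
Let $\widetilde\chi(a):=\langle\ch_y\,e^{-aD}\Td(\Sym^2\EE^\vee)\rangle_X$.
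If $\delta$ is small enough in terms of $\varphi$, then
\begin{itemize}
\item[{\rm(i)}] $\omega\{a:\calB_{Ra}(x)=\emptyset\}=\Psi_R(x/y)$ for all
$x\ge y$ and $R>0$;
\item[{\rm(ii)}] $\int\chi(\calJ_y^{\calB_{Ra}})\,d\omega
=\int\widetilde\chi(Ra)\,d\omega+o(1)$ as $R\to\infty$.
\end{itemize}
\end{prop}
\begin{proof}
Let $\Lambda$ be $x/y$ with its Gram matrix divided by $R$. The event in
(i) is that $a_i\le\langle\Lambda,\rho\rangle$ for every $i$ and every
ray $\rho$ of $\Lambda$ belonging to $D_i$. If
$\langle\Lambda,\rho\rangle\le(1-\delta)\varphi(\rho)$ for some ray,
both sides vanish. Otherwise
$\langle\Lambda,\cdot\rangle\ge(1-\delta)\varphi$ on all cones. Any two
rays $\rho,\rho'$ whose factors in (\ref{eq:Psi}) differ from $1$ then
satisfy
$$
  (1-\delta)\varphi(\rho+\rho')<(1+\delta)(\varphi(\rho)+\varphi(\rho')).
$$
The function $\varphi$ is bounded on rays and has bounded denominators.
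So for small $\delta$ this forces $\rho$ and $\rho'$ to lie in a common
cone. Since the $D_i$ are smooth, distinct rays of a cone belong to
distinct $D_i$. The corresponding conditions are therefore independent,
which gives (i).

For small $\delta$ the divisor $-aD$ is $\pi$-ample for all $a$ in the
compact support of $\omega$. The bundle $\calV_{Ra}$ is the twist of one
of finitely many bundles by $-\lfloor Ra\rfloor D$. By Fujita's theorem
in its relative form \cite{ke}, a coherent sheaf twisted by a fixed
sufficiently $\pi$-ample divisor and by any $\pi$-nef divisor has no
higher direct images. Hence
$\chi(\calJ_y^{\calB_{Ra}})=\chi(X,\calV_{Ra})$ for large $R$.

Since $\Omega^1_X(\log)=\Sym^2\EE$, we have
$\Td X=\Td(\Sym^2\EE^\vee)\prod\frac{D_i}{1-e^{-D_i}}$. By Riemann--Roch
and Lemma \ref{lm:parabolic}(ii), the difference
$\chi(\calV_a)-\widetilde\chi(a)$ is a polynomial in $a$ whose
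coefficients are bounded periodic functions of mean zero. Expand these
in Fourier series. As $\omega$ has a smooth compactly supported density,
the integral of the difference at $Ra$ decays faster than any power of
$R$.
\end{proof}

\section{Zeta functions of lattices}
\label{sec:zeta}
We now compute the corresponding average of zeta values. Let $dT$ be the
Lebesgue measure on symmetric $n\times n$ matrices for which the even
matrices have covolume one. A function on $\calL_n$ can be written as
$f(T)=\sum_{u\in\GL(n,\ZZ)}\tilde f({}^tuTu)$, and we put
$$
  \int_{\calL_n}f:=\int_{T>0}\tilde f\,dT,\qquad
  \hat f_n(s):=\int_{\calL_n}f\,{\det}^{-s},\qquad e_n(s):=G_n-ns .
$$
The space $\calL_0$ is a point of mass one. Replacing $f$ by $f_R$
multiplies $\hat f_n(s)$ by $R^{e_n(s)}$.

On functions of lattices of bounded rank we use the associative Hall
product (cf.~\cite{ksv})
$$
  (f*f')(\Lambda):=\sum_{W\subset\Lambda\text{ primitive}}f(W)f'(\Lambda/W).
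$$
We say that $f$ has {\it small support} if for some $c$ it vanishes on
all lattices which are not $c$-small. The sum is then locally finite. We
call $f$ {\it local} if for some $c$ we have $f(\Lambda)=f(W)$ whenever
the primitive sublattice $W$ contains all vectors of norm at most $c$.
The function $\Psi$ is smooth, $\Psi(0)=1$, and by (b) it is local. By
(a) it vanishes on lattices with a very short non-zero vector.

\begin{lm}\label{lm:division}
Let $f,f'$ be local, with $f'(0)=1$. There is a unique $\alpha$ with
small support such that $f=\alpha*f'$. If $f$ and $f'$ are smooth and
vanish on lattices with a very short non-zero vector, then $\alpha$ is
smooth with compact support.
\end{lm}
\begin{proof}
We must define, by induction on the rank,
\begin{equation}\label{eq:recursion}
  \alpha(\Lambda)=f(\Lambda)-\sum_{W\ne\Lambda}\alpha(W)f'(\Lambda/W).
\end{equation}
Suppose $\Lambda$ is not $c$-small, with $c$ very large. By transference
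the dual lattice has a very short vector. So there is a primitive $W_1$
of corank one such that $\Lambda/W_1$ has very large minimum. By
induction all $W$ contributing to (\ref{eq:recursion}) lie in $W_1$. By
locality $f(\Lambda)=f(W_1)$ and $f'(\Lambda/W)=f'(W_1/W)$. Hence
$\alpha(\Lambda)=f(W_1)-(\alpha*f')(W_1)=0$.

Under the additional hypotheses $\alpha$ is smooth. A very short vector
of $\Lambda$ either lies in $W$ or has a very short non-zero image in
$\Lambda/W$. By induction all terms of (\ref{eq:recursion}) then vanish.
So the support is compact by Mahler's criterion.
\end{proof}

Next we count indices. The number of $\Gamma$-orbits of primitive
isotropic embeddings $\ZZ^r\to\ZZ^{2g}$ is
$$
  \kappa_r:=\frac{\nu_g}{\nu_h\,\ell^{2rh+G_r}},
$$
the denominator being the order of the image modulo $\ell$ of the
stabilizer in $\Sp(2g,\ZZ)$. For $y$ of rank $r$ and $0\le n\le g-r$ put
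$$
  \Sigma_{y,n}(f,s):=\frac{\kappa_r}{\kappa_{r+n}(\det y)^n}
  \sum_{\substack{x\ge y\bmod\Gamma_y\\ \rk x=r+n}}f(x/y)\det(x/y)^{-s}.
$$
A basis of $W_y$ has $\kappa_{r+n}/\kappa_r$ extensions modulo $\Gamma_y$
to a primitive isotropic embedding of $\ZZ^{r+n}$. In such a basis $x$
is given by an even matrix
$\left(\begin{smallmatrix}A&B\\{}^tB&T_y\end{smallmatrix}\right)$, and
$\Gamma_x$ fixes the basis. It follows that
\begin{equation}\label{eq:unfold}
  \Sigma_{y,n}(f,s)=\frac1{(\det y)^n}\sum_{B\in\ZZ^{n\times r}/\ZZ^{n\times r}T_y}\
  \sum_{A\text{ even}}(\tilde f\,{\det}^{-s})(A-BT_y^{-1}\,{}^tB).
\end{equation}
The outer sum has $(\det y)^n$ terms. For $y=0$ we obtain the sum of
$f\det^{-s}/|\op{Aut}|$ over the even lattices. For bounded $f$ the
series converges when $\op{Re}s$ is large, since the number of classes
of integral lattices grows polynomially with the determinant.

Let $\gamma$ be smooth with compact support, so that $\tilde\gamma$ can
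be chosen with the same properties. Poisson summation in
(\ref{eq:unfold}) gives
\begin{equation}\label{eq:poisson}
  \Sigma_{y,n}(\gamma_R,s)=R^{e_n(s)}\hat\gamma_n(s)+O(R^{-\infty}).
\end{equation}
Here and below $O(R^{-\infty})$ denotes an entire function of $s$ which
is $O(R^{-k})$ for every $k$ and $R\ge1$, {\it uniformly in $y$} and
locally uniformly in $s$. Summing over chains $y\le x\le x'$, we also get
\begin{equation}\label{eq:hall}
  \Sigma_{y,n}(f*f',s)=\sum_{j=0}^n\frac{\kappa_r}{\kappa_{r+j}(\det y)^j}
  \sum_{\substack{x\ge y\bmod\Gamma_y\\ \rk x=r+j}}
  \frac{f(x/y)}{\det(x/y)^{s-n+j}}\,\Sigma_{x,n-j}(f',s).
\end{equation}
If $f$ has small support, the sums on the right are finite.

By Lemma \ref{lm:division} we can write $\Psi=\gamma*\Psi_2$ with
$\gamma$ smooth of compact support and $\gamma(0)=1$. Define meromorphic
functions by $b_0=1$ and
\begin{equation}\label{eq:b}
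  (1-2^{e_n(s)})\,b_n(s)=\sum_{j=1}^n\hat\gamma_j(s-n+j)\,2^{e_{n-j}(s)}b_{n-j}(s).
\end{equation}
Put $\Delta_n(s):=\prod_{j=1}^n(1-2^{e_j(s)})$. Then $\Delta_nb_n$ is
entire, and $\Delta_n$ has no zeroes with $\op{Re}s<1$.

\begin{prop}\label{prop:zeta}
The functions $\Sigma_{y,n}(\Psi_R,s)$ and $\Sigma_{y,n}(1,s)$ extend
meromorphically to $\CC$ and are holomorphic for $\op{Re}s<1$. Moreover
\begin{equation}\label{eq:asymptotic}
  \Sigma_{y,n}(\Psi_R,s)=R^{e_n(s)}b_n(s)+\Delta_n(s)^{-1}O(R^{-\infty}).
\end{equation}
\end{prop}
\begin{proof}
We prove (\ref{eq:asymptotic}) by induction on $n$, the case $n=0$ being
trivial. Apply (\ref{eq:hall}) to $\Psi_R=\gamma_R*\Psi_{2R}$. The term
$j=0$ is $\Sigma_{y,n}(\Psi_{2R},s)$. In the other terms substitute
(\ref{eq:asymptotic}) for $\Sigma_{x,n-j}$. The errors are uniform in
$x$. By (\ref{eq:unfold}) their weights have absolute sum bounded by a
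power of $R$, uniformly in $y$. To the main terms we apply
(\ref{eq:poisson}). Since $e_j(s-n+j)+e_{n-j}(s)=e_n(s)$, we obtain from
(\ref{eq:b})
$$
  \Sigma_{y,n}(\Psi_R,s)-\Sigma_{y,n}(\Psi_{2R},s)
  =R^{e_n(s)}(1-2^{e_n(s)})b_n(s)+\Delta_{n-1}(s)^{-1}O(R^{-\infty}).
$$
For large $\op{Re}s$ we have $\Sigma_{y,n}(\Psi_R,s)\to0$ as
$R\to\infty$, by dominated convergence. Adding the identities for
$R,2R,4R,\dots$ gives (\ref{eq:asymptotic}) for such $s$. The series of
errors converges for all $s$, and this gives the continuation.

Finally write $1=\alpha*\Psi$ by Lemma \ref{lm:division}. Then
(\ref{eq:hall}) expresses $\Sigma_{y,n}(1,s)$ through finitely many of
the functions $\Sigma_{x,n-j}(\Psi,s)$.
\end{proof}

\section{The Hilbert function}
\label{sec:hilbert}
For the induction we need a statement about all indices and all
vanishing conditions. Put $c_r:=\nu_h\ell^{rh}P_r(\sigma)$ and
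$$
  Z_y^\calB(s):=\sum_{\substack{x\ge y\bmod\Gamma_y\\ \calB(x)=\emptyset}}
  c_{\rk x}\,(\det x)^{g-\rk x-s}.
$$
By (\ref{eq:moebius}) we have the finite expansion
\begin{equation}\label{eq:Zmoebius}
  Z_y^\calB(s)=\sum_{x\ge y\bmod\Gamma_y}\mu_\calB(x)\,Z_x^\emptyset(s).
\end{equation}
This holds separately for the terms of each rank. So by Proposition
\ref{prop:zeta} each of these parts extends meromorphically and is
holomorphic at $s=0$.

\begin{thm}\label{thm:general}
For every index $y$ and every vanishing condition $\calB$,
$$
  \chi(\calJ_y^\calB)=Z_y^\calB(0).
$$
\end{thm}
\begin{proof}
We use descending induction on $r=\rk y$. For $r=g$ the space $S_y$ is a
point, and both sides equal $\dim\sigma$.

Let $r<g$. Compare Proposition \ref{prop:resolution} with
(\ref{eq:Zmoebius}). The terms with $x>y$ agree by induction, and
$\mu_\calB(y)=1$. Hence
$$
  E:=\chi(\calJ_y^\calB)-Z_y^\calB(0)
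$$
does not depend on $\calB$. Take $\calB=\calB_{Ra}$ and integrate
against $\omega$. For fixed $R$ only finitely many conditions occur, so
this commutes with analytic continuation. Proposition
\ref{prop:average}(i) gives
$$
  \int Z_y^{\calB_{Ra}}(0)\,d\omega=(\det y)^h\sum_{n=0}^h
  c_{r+n}\frac{\kappa_{r+n}}{\kappa_r}\,\Sigma_{y,n}(\Psi_R,n-h).
$$
By Proposition \ref{prop:average}(ii) and (\ref{eq:asymptotic}), the
identity
\begin{equation}\label{eq:polynomial}
  \int\widetilde\chi(Ra)\,d\omega=E+(\det y)^h\sum_{n=0}^h
  c_{r+n}\frac{\kappa_{r+n}}{\kappa_r}\,b_n(n-h)\,R^{G_h-G_{h-n}}
\end{equation}
holds up to $o(1)$. Both sides are polynomials in $R$, so it holds
exactly. The constant term on the left is
$\widetilde\chi(0)=c_r(\det y)^h$, and that on the right is
$E+c_r(\det y)^h$. Thus $E=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hilbert}]
Take $y=0$, and let $\calB$ consist of the indices of rank one and
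determinant less than $2m$. Then $\calB(x)=\emptyset$ means that all
non-zero vectors of $x$ have norm at least $2m$. The continuation of
$\zeta_r(m,s)$ follows from (\ref{eq:moebius}) and Proposition
\ref{prop:zeta}, as above. Since
$c_r\kappa_r=\nu_g\ell^{-N_r}P_r(\sigma)$, the right hand side of
(\ref{eq:main}) is $Z_0^\calB(0)$.

The rays of the perfect cone decomposition are exactly the $v\otimes v$.
So the pushforward of $\sigma(\EE)(-mD_\ell)$ to $S_0$ is
$\calJ_0^\calB$. It remains to show that the higher direct images
vanish, and that the higher cohomology vanishes in the stated range.

The variety $\Perfl$ has toric singularities and $\QQ$-Cartier canonical
divisor $(g+1)L-D_\ell$, so it is log terminal. The Kawamata--Viehweg
theorem \cite[\S1-2]{kmm} says that on such a variety a $\QQ$-Cartier
Weil divisor has no higher direct images under a projective map if its
difference with the canonical divisor is relatively nef and big.

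We may assume $\sigma$ irreducible. On the flag bundle $F$ of $\EE$
there is a line bundle $M$ whose derived pushforward is $\sigma(\EE)$.
We have
$$
  M-mD_\ell-K_F=M'+\frac{m-1}{\ell}(12L-\ell D_\ell)
  +\Bigl(k_g-2g-\frac{12(m-1)}\ell\Bigr)L,
$$
where $M'$ has the weight $(k_i-k_g+2(g-i))_i$. This weight is strictly
decreasing and non-negative, and the Hodge bundle is nef. So $M'$ is nef
and relatively ample. The second summand is nef by \cite{sb}, and $L$ is
the pullback of an ample class on $S_0$. Hence the sum is always nef and
big relative to $S_0$. It is nef and big if the last coefficient is
positive. For $\sigma=\det^k$ we argue on $\Perfl$ itself, with the
class $(k-g-1)L-(m-1)D_\ell$.
\end{proof}

\section{Intersection numbers on $\Perf$}
\label{sec:numbers}
We first recall a mean value formula in the style of Siegel and Rogers
\cite{rog}. Let $h\ge0$ and $d=2h+r+1$. A lattice of rank $r$ with an
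$r$-tuple of independent vectors is the same as a Gram matrix $T$ on
$\ZZ^r$ together with a group $\Lambda\supset\ZZ^r$ of finite index $i$.
Passing to a basis of $\Lambda$ multiplies $\det T^h\,dT$ by $i^{-d}$.
The sum of $i^{-s}$ over all such $\Lambda$ is
$\prod_{j=0}^{r-1}\zeta(s-j)$. Hence, for $F\ge0$,
\begin{equation}\label{eq:mean}
  \int_{\calL_r}{\det}^h\!\!\sum_{v_1,\dots,v_r\text{ indep.}}\!\!F(\op{Gram}(v))
  =\prod_{j=0}^{r-1}\zeta(d-j)\int_{T>0}F(T)\det T^h\,dT.
\end{equation}
The product is finite, as $d-j\ge2$.

For a local function $f$ define $\mu_f$ by $f=\mu_f*1$. Suppose that
$|f|\le1$ and that $f$ is local with constant $c$. Then
(\ref{eq:recursion}) shows by induction that $\mu_f(\Lambda)=0$ unless
$\Lambda$ is $c$-small. It also shows that $|\mu_f(\Lambda)|$ is at most
the number of chains of primitive $c$-small sublattices ending in
$\Lambda$. Therefore
\begin{equation}\label{eq:majorant}
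  |\mu_f(\Lambda)|\le2^r\,\#\{\text{independent $r$-tuples of vectors of norm}\le c\}.
\end{equation}
By (\ref{eq:mean}) the right hand side is integrable against $\det^h$.

\begin{lm}\label{lm:b}
For $h\ge0$ we have $b_r(-h)=\int_{\calL_r}\mu_\Psi\det^h$.
\end{lm}
\begin{proof}
From $\Psi=\gamma*\Psi_2$ we get $\mu_\Psi*1=\gamma*(\mu_\Psi)_2*1$, and
so $\mu_\Psi=\gamma*(\mu_\Psi)_2$. Unfolding the Hall product gives the
integral version of (\ref{eq:hall}),
$$
  \widehat{(f*f')}_n(s)=\sum_{j=0}^n\hat f_j(s-n+j)\,\hat f'_{n-j}(s).
$$
Here the factor $\det(W)^{n-j}$ is the volume of the torus of
off-diagonal blocks. Thus the convergent integrals
$\int_{\calL_n}\mu_\Psi\det^h$ satisfy the recursion (\ref{eq:b}) at
$s=-h$, and this recursion has a unique solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:numbers}]
Take $y=0$. By Lemma \ref{lm:b}, equation (\ref{eq:polynomial}) reads
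\begin{equation}\label{eq:prelimit}
  \int\widetilde\chi(Ra)\,d\omega=\nu_g\sum_{r=0}^g(R/\ell)^{N_r}P_r(\sigma)
  \int_{\calL_r}\mu_\Psi\,{\det}^{g-r}.
\end{equation}
Let $\varphi^0$ be the function which is linear on the perfect cones and
equals $1$ on each $v\otimes v$. It is concave, and
$\sum\varphi_i^0D_i$ is the pullback of $D_\ell$ to $X$. We apply
(\ref{eq:prelimit}) to the polarization functions
$\varphi^0+\epsilon\varphi$ with rational $\epsilon>0$, and let
$\epsilon$ and $\delta$ tend to zero.

The measure $\omega$ tends to the point mass at $(\varphi_i^0)$. We have
$\langle\Lambda,\rho\rangle\ge\frac12\min(\Lambda)\varphi^0(\rho)$ for
all rays. So $\Psi(\Lambda)$ tends to $1$ if $\min\Lambda>2$, and by (a)
it tends to $0$ if $\min\Lambda<2$. As in (\ref{eq:moebius}), the
characteristic function of $\{\min\ge2\}$ is $\mu*1$. The functions
$\Psi$ are local with a common constant. Hence $\mu_\Psi\to\mu$ almost
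everywhere, with the majorant (\ref{eq:majorant}). With $u=R/\ell$ we
obtain
$$
  \langle\ch\sigma(\EE)\Td(\Sym^2\EE^\vee)\,e^{-uD}\rangle_\Perf
  =\sum_{r=0}^gu^{N_r}P_r(\sigma)\int_{\calL_r}\mu\,{\det}^{g-r}.
$$

Mumford's relation $c(\EE)c(\EE^\vee)=1$, see \cite{vdg2}, gives
$\Td(\EE^\vee)=e^{-L/2}$. So $P_r(\sigma)$ is obtained by applying the
characteristic class $\ch\sigma\cdot\Td(\Sym^2(\cdot)^\vee)$ to the
bundle $\EE\oplus\calO^r$ on $\Perfh$. As $\sigma$ varies, these classes
span all polynomials in the Chern classes, modulo terms of degree
greater than $G$. By linearity
$$
  \frac{(-u)^N}{N!}\langle Q\,D^N\rangle_\Perf=\sum_{r=0}^gu^{N_r}
  \langle Q(\lambda_1,\dots,\lambda_h,0,\dots,0)\rangle_\Perfh
  \int_{\calL_r}\mu\,{\det}^h .
$$
For reasons of degree only a term with $N_r=N$ can be non-zero.

If $M(\Lambda)$ does not span, then $\mu(\Lambda)=0$. Otherwise
$\mu(\Lambda)$ is the M\"obius invariant of the loopless matroid
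$M(\Lambda)$. Order its elements, and call a circuit with its least
element removed a broken circuit. By the theorem of Whitney and Rota
\cite[\S7]{ro}, $(-1)^r\mu(\Lambda)$ is the number of bases which
contain no broken circuit, and this number is positive. Thus
$\mu=(-1)^r|\mu|$ and $\theta_{g,r}>0$. The last assertion of the
theorem follows since $a_0^{(h)}>0$.
\end{proof}

\begin{cor}\label{cor:quasi}
For $m\ge1$ the value $\zeta_r(m,r-g)$ is a quasi-polynomial in $m$ with
rational coefficients and leading term $(-1)^r\theta_{g,r}m^{N_r}$.
\end{cor}
\begin{proof}
Take $\sigma=\det^k$, and fix $m$ modulo the Cartier index of $D_\ell$.
Then the left hand side of (\ref{eq:main}) is a rational polynomial in
$(k,m)$ with top part $\nu_g\langle(kL-mD/\ell)^G\rangle/G!$. The
polynomials $P_r(\det^k)$ have the distinct degrees $G_h$, so we can
compare coefficients.
\end{proof}

\section{The product formula}
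\label{sec:product}
In this section we prove Theorem \ref{thm:product}. We shall see that in
the integral $\theta_{g,r}$ a typical lattice has only $r$ pairs of
short primitive vectors.

Let $\bas(\Lambda)$ be the number of bases of $\Lambda\otimes\QQ$
contained in $M(\Lambda)$. Every independent tuple is uniquely of the
form $(n_1v_1,\dots,n_rv_r)$ with $v_i$ primitive and $n_i\ge1$. So
restricting (\ref{eq:mean}) to primitive vectors divides its right hand
side by $\zeta(d)^r$.

By Wishart's formula, Lebesgue measure on $(\RR^d)^r$ induces on Gram
matrices $S$ the measure
$$
  \frac{\pi^{dr/2}}{\prod_{j=0}^{r-1}\pi^{j/2}\Gamma(\frac{d-j}2)}\,
  \det S^{\,h}\prod_{i\le j}dS_{ij}.
$$
We apply this to a product of unit balls and put $T=2S$, which
contributes a factor $2^{N-r}$. Each basis gives $2^rr!$ tuples, so
$$
  \int_{\calL_r}\bas\cdot{\det}^h=\frac{2^{N-2r}}{r!}\prod_{j=0}^{r-1}
  \frac{\pi^{j/2}\,\Gamma(\frac{d-j}{2})\,\zeta(d-j)}{\Gamma(\frac d2+1)\,\zeta(d)}.
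$$
By Theorem \ref{thm:numbers} the formula of Theorem \ref{thm:product}
therefore holds, with $1-\varepsilon_{g,r}$ the expected value of
$|\mu|/\bas$ for the following random lattice with a basis. Choose
$\Lambda\supset\ZZ^r$, with the standard vectors $v_i$ primitive, with
probability proportional to $[\Lambda:\ZZ^r]^{-d}$. Independently choose
$u_1,\dots,u_r$ uniformly in the unit ball $\mathbb B\subset\RR^d$, and
put $T=2\op{Gram}(u)$. Since $1\le|\mu|\le\bas$, we get
$$
  0\le\varepsilon_{g,r}<1,\qquad \varepsilon_{g,r}\le\Prob(\bas>1).
$$
In particular $\varepsilon_{g,1}=0$. From now on $r\ge2$.

\begin{lm}\label{lm:ball}
Let $q=(q_0,\dots,q_r)\in\ZZ^{r+1}$ have $q_0>0$ and at least three
non-zero entries. Put
$p(q):=q_0^{-d}\Prob(|\sum_{i\ge1}q_iu_i|<q_0)$. Then
$p(q)\le(e/|q|^2)^{d/2}$. If $|q|^2=3$, then $p(q)\le(3/4)^{d/2}$.
\end{lm}
\begin{proof}
We follow Ball's method for sections of cubes \cite{ba}. Let
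$H\subset(\RR^d)^{r+1}$ be the subspace $\sum_{i\ge0}q_iu_i=0$.
Forgetting $u_0$ multiplies volumes in $H$ by $(q_0/|q|)^d$. Hence
$$
  p(q)=|q|^{-d}\op{vol}(H\cap\mathbb B^{r+1})/\op{vol}(\mathbb B)^r.
$$
Put $t_i:=1-q_i^2/|q|^2$, so that $\sum t_i=r$. The maps
$p_i:H\to\RR^d$, $u\mapsto u_i/\sqrt{t_i}$, satisfy $p_ip_i^*=1$ and
$\sum t_ip_i^*p_i=1$. Under these conditions the geometric
Brascamp--Lieb inequality, see \cite{bcct}, states that
$\int_H\prod(f_i\circ p_i)^{t_i}\le\prod(\int f_i)^{t_i}$ for $f_i\ge0$.
Taking characteristic functions of balls, we find
$$
  p(q)\le\Bigl(|q|^{-2}\prod t_i^{-t_i}\Bigr)^{d/2}.
$$
Since $t^{-t}\le e^{1-t}$, the product is at most $e$. For $|q|^2=3$ it
is $9/4$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:product}]
Recall that $d\ge r+1$. All constants below are absolute. First,
$$
  \Prob([\Lambda:\ZZ^r]>4^d)\le2^{-d}\prod_{j=0}^{r-1}\zeta(d-j-\tfrac12)=O(2^{-d}).
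$$
Suppose the index is at most $4^d$ and $\bas>1$. Then there is a further
short vector $(q_1,\dots,q_r)/q_0$, with $q$ primitive, $q_0\le4^d$, and
$q$ as in Lemma \ref{lm:ball}. Together with $\ZZ^r$ this vector
generates a group in which $\ZZ^r$ has index $q_0$. So it lies in
$\Lambda$ with probability at most $\zeta(d)^rq_0^{-d}=O(q_0^{-d})$. It
thus suffices to bound $\sum p(q)$ over these $q$.

There are $O(r^2)$ vectors with $|q|^2=3$, and they contribute
$O(r^2(3/4)^{d/2})$. The number of vectors with $4\le|q|^2\le400$ is
polynomial in $d$. As $e/4<3/4$, they contribute $O((3/4)^{d/2})$. For
the others we use, for $i\ge0$,
$$
  \#\{q\in\ZZ^j:|q|^2\le4^id\}\le e^d\Bigl(\sum_{n\in\ZZ}e^{-n^2/4^i}\Bigr)^j
  \le e^d(3\cdot2^i)^j .
$$
The vectors with $400<|q|^2\le d$ contribute at most $(9e^3/400)^{d/2}$,
and $9e^3/400<1/2$. For $i\ge1$, those with $4^{i-1}d<|q|^2\le4^id$ and
$q_0\le4^d$ contribute at most
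$$
  4^de^d(3\cdot2^i)^{d-1}\Bigl(\frac{e}{4^{i-1}d}\Bigr)^{d/2}
  \le2^{-i}(C/d)^{d/2}.
$$
Summing over $i$ gives the upper bound for $\varepsilon_{g,r}$.

For the lower bound, order $M(\Lambda)$ at random. By the broken circuit
theorem $\varepsilon_{g,r}$ is the probability that our basis contains a
broken circuit. If $|u_1+u_2|<1$, then $v_1$, $v_2$ and the primitive
vector on the line through $v_1+v_2$ form a circuit. The last of these
is least with probability $1/3$. The inequality $|u_1+u_2|<1$ holds
whenever the angle between $u_1$ and $u_2$ exceeds $2\pi/3$. Hence
$\varepsilon_{g,r}\ge(3/4)^{d/2+o(d)}$.
\end{proof}

\section{Numerical examples}
\label{sec:examples}
In terms of Bernoulli polynomials,
$\zeta_1(m,-h)=-2^{h-1}B_{h+1}(m)/(h+1)$. In rank two we sum over the
reduced matrices
$\left(\begin{smallmatrix}2m&b\\b&2c\end{smallmatrix}\right)$ with
$-m<b\le m\le c$. Their weight is $1/4$ if $c>m$ and $1/8$ if $c=m$,
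except that it is $1/12$ if $b=c=m$. The sum over $c$ is a Hurwitz zeta
function, and we find
\begin{multline*}
  \zeta_2(m+1,-h)-\zeta_2(m,-h)=\frac{(3m^2)^h}{24}\\
  +\frac14\sum_{-m<b\le m}\left(\frac{(4m)^h}{h+1}
  B_{h+1}\Bigl(m-\frac{b^2}{4m}\Bigr)+\frac{(4m^2-b^2)^h}2\right).
\end{multline*}
With Siegel's value $\zeta_2(1,0)=1/96$, see \cite{wa}, Theorem
\ref{thm:hilbert} becomes for $g=2$
\begin{multline*}
  \frac{\chi(kL-mD_\ell)}{\nu_2}=\frac{(k-1)(k-2)(2k-3)}{34560}
  -\frac{(2k-3)B_2(m)}{96\,\ell^2}\\
  +\frac{(2m-1)(22m^2-22m+3)}{288\,\ell^3}.
\end{multline*}
For any $g\ge2$ the leading term of the sum over $b$ is an integral. By
Corollary \ref{cor:quasi} the number which is given in \cite{egh} as a
sum of three terms (I), (II), (III) is therefore
$$
  a_{2g-1}^{(g)}=-4^{g-2}(2g-3)!\;a_0^{(g-2)}\int_{-1/2}^{1/2}(1-t^2)^{g-1}dt .
$$
Its first values, and the accuracy of the product formula, are as
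follows.
$$
 \begin{array}{|c|ccccc|}
 \hline
 g&2&3&4&5&6\\ \hline
 \vphantom{\dfrac12}a_{2g-1}^{(g)}&-\frac{11}{12}&-\frac{203}{240}&
 -\frac{1759}{3360}&-\frac{59123}{45360}&-\frac{488293}{13860}\\
 1-\varepsilon_{g,2}&0.50&0.76&0.85&0.90&0.93\\ \hline
 \end{array}
$$
For $g\le5$ these values agree with the table in the arXiv version of
\cite{egh}. For $g=6$ there is agreement once the entries (II) and (III)
of that table are halved. This suggests that $a_0^{(4)}$ was taken there
on the coarse moduli space.

\section{Further comments}
\label{sec:comments}
Theorem \ref{thm:general} does not refer to a fan. It applies to any
positive orders of vanishing along the boundary divisors of any toroidal
compactification, and by Serre vanishing it gives the dimension of the
corresponding space of modular forms in large weight. For $y\ne0$ and
$\calB=\emptyset$ it gives in the same way the dimension of the space of
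Jacobi cusp forms of level $\ell$, of any degree and any matrix index.

Theorems \ref{thm:numbers} and \ref{thm:product} concern $\Perf$ itself,
but Theorem \ref{thm:hilbert} needs $\ell\ge3$. For $\ell=1,2$ the
Euler characteristic receives further contributions from elements of
finite order, and we have not computed these.

\end{document}
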